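\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumptions}[theorem]{Assumptions List}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\B}{\mathbf B}

\title{Deterministic diffusion for a quasi-periodically kicked Newtonian particle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain Brownian motion from a smooth Hamiltonian system without noise. A particle in a periodic potential receives kicks from a second periodic potential at quasi-periodic times. The kicks may be arbitrarily weak, and the timing is given by almost any $C^\infty$ function, which may be arbitrarily close to a constant. On a set of trajectories of asymptotically full volume, the rescaled speed converges to the modulus of a Brownian motion with an explicit diffusion constant. The momentum converges to Brownian motion, or to reflected Brownian motion if the low energies form a barrier, and the position scales as $t^{3/2}$. There are two steps: (1) at high energy, stretching and the conservation of area yield a diffusion equation; (2) the low energy region, about whose dynamics nothing is assumed, is shown to become either invisible or perfectly reflecting.
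\end{abstract}

\section{Introduction}

A basic task of nonequilibrium statistical mechanics is to find Brownian motion in the solutions of Hamilton's equations. Clark and Maes \cite{CM} took an intermediate step for a particle in a periodic potential. They let it be kicked by random amounts at the rings of a Poisson clock and proved, under a reflection symmetry, that its momentum is asymptotically Brownian while its position spreads as $t^{3/2}$. As they point out, the noise in their equation is postulated. The purpose of this paper is to remove it.

With Hamiltonian kicks and a deterministic clock one arrives at Chirikov's problem \cite{Chirikov}. Momentum diffusion is predicted there by treating successive phases as independent, but smooth systems generally contain invariant tori and islands, and the uniform hyperbolicity available for dispersing billiards \cite{BS} is absent. Rigorous work has therefore used independent random maps \cite{BXY,CGK}, a diverging parameter \cite{BDZ}, or specially constructed sets of orbits \cite{MS}. Recently, Dolgopyat, Fayad and Okunev \cite{DFO} obtained a central limit theorem for the periodic repetition of a long random sequence of maps, up to times exponential in the period. Positive entropy of the standard map at large coupling \cite{OAI} and ergodicity of $C^1$-generic volume-preserving maps \cite{TL} have also been established, without a limit law.

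We let the time between kicks depend smoothly on an angle which advances by a Diophantine rotation. The driving then has just two frequencies and zero entropy; quasi-periodic kicking is familiar in physics from \cite{CGS}. We prove the scaling limit of \cite{CM}, or its reflected version, as time tends to infinity for one fixed $C^\infty$ system. No symmetry, hyperbolicity or large parameter is assumed. In particular, the result applies to the weakly kicked rotor, all of whose momenta are bounded under periodic kicking, after an arbitrarily small smooth modulation of the kick times.

Several ideas are borrowed. Unvisited parts of a frozen medium act as noise in \cite{KP}, and random perturbations on many scales serve this purpose in \cite{TL}. Random expansions of a quasi-periodic profile appear in localization theory \cite{Chu}. The passage to a fixed medium through two independent trajectories is as in \cite{BoSz}. Contraction on average in a negative Sobolev norm is used for random diffeomorphisms in \cite{DD}, see also \cite{BBP}, and Section~\ref{SecDrift} uses Nash's energy method \cite{Nash}. Our main work is to pass from time intervals on which the phases look independent, which are only logarithmically long, to all times, on an infinite phase space containing a region that we cannot analyze.

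Section~\ref{SecResult} describes the model and the results. Section~\ref{SecMarkov} compares the motion with a Markov chain having extremely weak noise. That chain is studied at high energy in Sections~\ref{SecHigh} and~\ref{SecDrift}. The modulus and the sign of its momentum are treated in Sections~\ref{SecAbs} and~\ref{SecSign}. Section~\ref{SecMain} returns to the deterministic system. Two auxiliary lemmas are proved in the appendices.

\section{Main result}\label{SecResult}

\subsection{Informal description}

Let $\T=\R/\Z$. The position and momentum $(X_t,K_t)$ evolve with the Hamiltonian
$$\tfrac12k^2+V(x)+W(x)\sum_{n\geq1}\delta(t-t_n),\qquad t_0=0,\quad t_{n+1}-t_n=\ell_n:=\ell(\theta+n\alpha),$$
where $V$, $W$ and the \emph{profile} $\ell>0$ are functions on $\T$. Write $\Phi^t$ for the flow of $H=\frac12k^2+V(x)$ on the cylinder $\T\times\R$, and $\cK(x,k)=(x,k+F(x))$ with $F=-W'$ for the kick. The state just after the $n$th kick obeys
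$$z_{n+1}=\cK\Phi^{\ell_n}(z_n).$$
Together with $\theta\mapsto\theta+\alpha$, this is a volume-preserving diffeomorphism of $\T\times\T\times\R$.

At large momentum the particle travels about $k\ell_n$ between kicks. Details of the profile of size $1/|k|$ therefore shift it by a whole period. The faster it moves, the longer the stretches over which the kick positions resemble independent uniform variables. This suggests the diffusion constant
\begin{equation}\label{Sigma}
\sigma=\frac{\sigma_0}{\int_0^1\ell(\theta)\,d\theta},\qquad \sigma_0=\int_0^1F(x)^2\,dx.
\end{equation}
At low momentum there is no such mechanism. Trajectories may be trapped, and an invariant torus may separate the two ends of the cylinder. A limit theorem has to allow for both possibilities.

\subsection{Strategy of proof}

We write a typical profile as a sum of independent contributions on all dyadic scales. Over $N$ kicks, a sufficiently fine scale acts as a noise of size $e^{-C\log^2N}$. Averaging over that scale gives a Markov chain, whose statistics are close to those of the deterministic system.

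This noise is far too weak to move the particle appreciably. A much coarser scale, however, randomizes the phases during a power of $\log N$ kicks, and the resulting stretching carries inhomogeneities down to lengths at which the noise erases them. The coarse scale cannot be averaged over the full time interval, since it is sampled repeatedly. We fix it and control the drift which it leaves behind. The cancellation comes from the vanishing of the net flux of area across every energy curve, which takes over the role played by symmetry in \cite{CM}.

The low energy region enters only through its volume and through the flux across it. We show that a flux which is not too small at one large scale persists at all larger scales.

\subsection{Main theorem}

\begin{assumptions}\label{Assump}\text{ }
\begin{enumerate}[I.]
\item $V\in C^\infty(\T)$.
\item $W$ is real-analytic and not constant.
\item For some $c>0$ and some integer $\nu\geq1$, $\operatorname{dist}(n\alpha,\Z)\geq cn^{-\nu}$ for all $n\geq1$.
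\end{enumerate}
\end{assumptions}

Fix $\beta\in C_c^\infty((-1,1))$ with $0\leq\beta\leq1$ and $\beta=1$ on $[-\frac34,\frac34]$. Let $\xi_{i,m}$, for $i\geq1$ and $m\in\Z/2^i\Z$, be independent with a common $C^1$ density supported in $[-1,1]$. Given any positive $\ell^0\in C^\infty(\T)$ and any $0<a\leq\frac12\min\ell^0$, put
\begin{equation}\label{Profile}
\ell(\theta)=\ell^0(\theta)+\sum_{i\geq1}a_i\sum_{m\in\Z}\xi_{i,m}\,\beta(2^i\theta-m),\qquad a_i=a\,2^{-i^2}.
\end{equation}
Every realization is smooth, takes values in a fixed interval $[\ell_-,\ell_+]\subset(0,\infty)$, and is within $O(a)$ of $\ell^0$ in each $C^r$ norm.

Call an initial point $(\theta,x,k)$ \emph{active} if $\limsup_{t\to\infty}\log|K_t|/\log t>0$. The active points form an invariant set $\cA$, outside of which $|K_t|\leq t^{o(1)}$.

\begin{theorem}[Main result]\label{Main}
Assume List~\ref{Assump}. For almost every profile \eqref{Profile} the following hold, with $\B$ a Brownian motion of variance $\sigma s$ at time $s$, and $\sigma$ given by \eqref{Sigma}.
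\begin{enumerate}
\item The fraction of the volume of $\{|k|\leq r\}$ occupied by $\cA$ tends to one as $r\to\infty$.
\item For every absolutely continuous law of $(\theta,X_0,K_0)$ carried by $\cA$, the process $t^{-1/2}|K_{st}|$ converges in distribution to $|\B_s|$ as $t\to\infty$.
\item One of two alternatives holds.
\begin{enumerate}[(a)]
\item For every such law, $(t^{-3/2}X_{st},t^{-1/2}K_{st})$ converges in distribution to $(\int_0^s\B_r\,dr,\B_s)$.
\item Up to a null set, $\cA$ is the disjoint union of two invariant sets $\cA_\pm$ of infinite volume. For absolutely continuous laws carried by $\cA_\pm$, the same pair converges in distribution to $\pm(\int_0^s|\B_r|\,dr,|\B_s|)$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Convergence refers to the locally uniform topology. Once the profile has been chosen, only the initial point is random. Since $\ell^0$ is arbitrary, the conclusions hold for a prevalent set of positive smooth profiles in the sense of \cite{HSY}. We do not exhibit a particular profile, and strictly periodic kicking is not covered.

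Alternative (b) is forced whenever an invariant torus separates the two ends. Alternative (a), which is the conclusion of \cite{CM}, also occurs, however weak the kicks are.

\begin{proposition}\label{Example}
Assume List~\ref{Assump} with $V=0$, and let $a=\frac12$. For every $\epsilon>0$ there is a smooth $\ell^0$ with values in $[1,5]$ for which alternative (a) has probability at least $1-\epsilon$.
\end{proposition}

\section{A Markov approximation}\label{SecMarkov}

Above the energy $\max V$, the orbits of $\Phi^t$ are the closed curves $k=\pm\sqrt{2(H-V(x))}$. Let $I=\int_0^1k\,dx$ be the signed action and $\vartheta\in\T$ the conjugate angle, so that $\dot\vartheta=\omega(I)$ and the area element is $dz=d\vartheta\,dI$. Put $I=0$ where $H\leq\max V$. Expanding the square root shows that $(\vartheta,I)-(x,k)$, its first derivatives, and $\omega'(I)-1$ are all $O(1/|k|)$. Thus $I-k$ is bounded, one step changes $I$ by a bounded amount, and $\{|I|\leq r\}$ has area $2r$ for large $r$.

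The flights preserve $I$, and the kick adds a function of mean zero to any graph over $\T$. Consequently the dynamics has \emph{zero flux}: for large $|y|$, any sequence of steps carries equal areas upward and downward across the curve $I=y$.

Throughout, $j$ is a large integer and
\begin{equation}\label{Scales}
N=2^j,\qquad \kappa=2^{j^{1/10}},\qquad L=j^{100},\qquad \lambda=j\sqrt L,\qquad w=j^{-5}\sqrt L.
\end{equation}
Here $N$ is the time horizon, $\kappa$ the threshold for high energy and $L$ the length of a block of steps. A quantity is \emph{negligible} if it is $O(e^{-cj^2})$, and an event is \emph{overwhelming} if its complement has negligible probability. Constants and thresholds for $j$ may depend on $V,W,\alpha,a$ and on upper and lower bounds for $\ell^0$, but not on derivatives of $\ell^0$.

We call the $i$th term of \eqref{Profile} level $i$. Its values at points which are $2^{1-i}$ apart are independent, and each value has a density $f$ with $\|f\|_\infty+\|f'\|_1\leq C/a_i$. Let $\E_j$ denote averaging over level $(\nu+3)j$ alone, the other levels being fixed. By Assumption III, this level contributes independent amounts to $\ell_0,\dots,\ell_{4N}$. For fixed $\theta$, the sequence $(z_n)_{n\leq4N}$ is therefore a Markov chain under $\E_j$. We call it \emph{the chain}. Its transition kernels depend on time and preserve area.

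\begin{lemma}\label{Replica}
Let $g$ be a probability density for $(\theta,z_0)$ whose $\theta$-marginal is bounded by $A$. If $\Psi$ is a function of $(\theta,z_0,\dots,z_{4N})$ with $|\Psi|\leq1$, then
$$\E\Big|\int g\,(\Psi-\E_j\Psi)\,d\theta\,dz_0\Big|^2\leq CAN^{-2}.$$
\end{lemma}

\begin{proof}
Write the square as an integral over two initial points, with angles $\theta,\theta'$. Under $\E_j$ the two factors are centered. They are independent unless $\theta-\theta'$ lies within $2N^{-\nu-3}$ of some $n\alpha$ with $|n|\leq4N$.
\end{proof}

\section{Estimates at high energy}\label{SecHigh}

Let $Q=Q_\theta$ be the kernel of the first $L$ steps of the chain. Let $G$ be the kernel on $\R$ of $L$ steps of the random walk whose increments are distributed as $F(\vartheta)$ with $\vartheta$ uniform. We compare them through
$$e(z,y)=Q\big(z,\{I>y\}\big)-G\big(I(z),(y,\infty)\big).$$
The norm $\|\cdot\|_1$ of a signed measure is its total variation.

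\begin{proposition}\label{Block}
Uniformly in $\theta$ and in points $z,z'$ with $\kappa\leq|I(z)|\leq N^2$ and $|I(z)-I(z')|\leq w$, the following are overwhelming events for the profile.
\begin{enumerate}
\item $Q(z,\{|I-I(z)|\geq\lambda\})\leq e^{-cj^2}$.
\item $\int e(z,y)^2\,dy\leq j^7$.
\item $\|Q(z,\cdot)-Q(z',\cdot)\|_1\leq1$.
\end{enumerate}
\end{proposition}

We prepare the proof with a change of variables and two lemmas. Put $I_*=I(z)$ and $y=I-I_*$. Everything takes place in a strip $|y|\leq CL$. Let $i=\lceil\log^2j\rceil$, and fix all levels except $i$ and $(\nu+3)j$. For $n<L$ we then have
$$\ell_n=\bar\ell_n+\zeta_n+\eta_n,$$
where $\bar\ell_n\in[\ell_-,\ell_+]$ is fixed, $\zeta_n$ comes from level $i$, $\eta_n$ comes from level $(\nu+3)j$, and all the $\zeta_n,\eta_n$ are independent. Let $\cF_n$ be generated by $\zeta_0,\dots,\zeta_{n-1}$.

Set $\varrho=L^{-10}$ and $\phi_n=(\bar\ell_n+\zeta_n)\omega(I_*)\bmod1$. The periodization of a density $f$ differs from one by at most $\|f'\|_1$. Hence the density of $\phi_n$ differs from one by at most $C/(a_i\kappa)\leq\varrho$. On the strip, the $n$th step differs from the map
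\begin{equation}\label{Model}
(\vartheta,y)\longmapsto\big(\vartheta',y+F(\vartheta')\big),\qquad\vartheta'=\vartheta+\bar\ell_ny+\phi_n,
\end{equation}
by at most $C(La_i+L/\kappa+N^2a_{(\nu+3)j})\leq\varrho$ in $C^1$.

By Lemma~\ref{Smooth}, we may replace the initial point $z$ by the uniform density $\pi_0$ on a square of side $2^{-Cj^2}$ around it. For large $C$ this changes the laws from time two onward by a negligible amount in total variation. Let $\pi_n$ be the density of the chain at time $n$. It is $\cF_n$-measurable and $\|\pi_n\|_2\leq2^{Cj^2}$.

We use wave vectors $q=(m,p)\in\Z\times\R$, integration over $q$ including summation over $m$. Write
$$\hat g(q)=\int g\,e^{-2\pi\mathrm i(m\vartheta+py)}\,d\vartheta\,dy,\qquad e^{-2\pi\mathrm ipF(\vartheta)}=\sum_{r\in\Z}c_p(r)e^{2\pi\mathrm ir\vartheta}.$$
The image $g'$ of $g$ under \eqref{Model} satisfies
\begin{equation}\label{Fourier}
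\hat g'(m',p)=\sum_mc_p(m'-m)\,e^{-2\pi\mathrm im\phi_n}\,\hat g(m,p+\bar\ell_nm).
\end{equation}
If $\phi_n$ is uniform, the cross terms in $|\hat g'|^2$ have mean zero. The mean power spectrum is then transported by the Markov kernel
\begin{equation}\label{Kernel}
M_\ell f(m,p)=\sum_r|c_{p'}(r)|^2f(m+r,p'),\qquad p'=p-\ell m,
\end{equation}
with $\ell=\bar\ell_n$. Lemma~\ref{Lyap} provides an integer $n_0$, a small $s>0$, and constants $\gamma<1$ and $\Lambda$ with the following property. For
$$u(q)=(1+|q|^2)^{-s},\qquad U=\min\{u,(1+\Lambda^2)^{-s}\},$$
every product $M$ of $n_0$ such kernels satisfies
\begin{equation}\label{Drift}
Mu\leq Cu,\qquad Mu\leq\gamma u\ \text{ on }\{|q|\geq\Lambda\},\qquad MU\leq(1-c1_{|q|\geq1})\,U.
\end{equation}
We take $s$ smaller than the exponent $c_0$ of Lemma~\ref{Smooth}, and write $\|g\|_{-s}^2=\int|\hat g|^2u\,dq$.

Let $\mathcal P_n$ transport densities under the chain from time $n$ to $n+n_0$. It is a contraction of $L^2$. For $\cF_n$-measurable $g$ supported in the strip,
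\begin{equation}\label{OneBlock}
\E\big[\|\mathcal P_ng\|_{-s}^2\,\big|\,\cF_n\big]\leq(1+C\varrho)\int|\hat g|^2Mu\,dq.
\end{equation}
Indeed, the true $n_0$-step map is the composition of the maps \eqref{Model}, followed by a map which is $C\varrho$-close to the identity in $C^1$. A cutoff extends the latter to a diffeomorphism of the cylinder with the same bound. Composition with it has norm at most $1+C\varrho$ on $L^2$ and $H^1$, hence on $H^s$ by interpolation. By duality the same bound holds for transport on $H^{-s}$. Averaging over the $\eta$'s does not increase the bound, and replacing the $\phi$'s by uniform phases costs another factor $1+C\varrho$.

The first lemma says that short waves are weak at most times.

\begin{lemma}\label{Short}
Let $D_n=\int_{|q|\geq1}|\hat\pi_n|^2U\,dq$. With overwhelming probability, $\sum_{n\leq L}\min(1,D_n)\leq j^4$.
\end{lemma}

\begin{proof}
Put $Z_n=\int|\hat\pi_n|^2U\,dq\leq D_n+2$. The function $u-U$ is supported in $|q|\leq\Lambda$. There, replacing the true steps by \eqref{Model} changes the Fourier transform of a probability density by $O(\varrho)$. Combining this with \eqref{OneBlock} and \eqref{Drift},
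$$\E[Z_{n+n_0}|\cF_n]\leq\int|\hat\pi_n|^2MU\,dq+C\varrho(1+Z_n)\leq Z_n-cD_n+C\varrho(1+Z_n).$$
By concavity of the logarithm,
$$\E[\log(1+Z_{n+n_0})|\cF_n]\leq\log(1+Z_n)-c\min(1,D_n)+C\varrho.$$
We have $0\leq\log(1+Z_n)\leq Cj^2$. Summing over each residue class modulo $n_0$ shows that, from any time on, the remaining sum of the $\min(1,D_n)$ has conditional mean at most $C_1j^2$. It therefore exceeds $2C_1j^2$ with conditional probability at most $\frac12$. Restart whenever this happens. A total of $j^4$ requires at least $cj^2$ restarts.
\end{proof}

The second lemma treats the long waves. Put $\mu(p)=c_p(0)$. Since $F$ is continuous and not constant, $1-|\mu(p)|^2\geq cp^2$ for $|p|\leq1$.

\begin{lemma}\label{Long}
Let $\Delta_n(p)=\hat\pi_n(0,p)-\mu(p)^n\hat\pi_0(0,p)$. With overwhelming probability,
$$\int_{-1}^1\frac{|\Delta_L(p)|^2}{p^2}\,dp+\sum_{n\leq L}\int_{-1}^1|\Delta_n(p)|^2\,dp\leq Cj^6.$$
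\end{lemma}

\begin{proof}
Let $|p|\leq1$ and $B_n(p)^2=\sum_{m\neq0}m^{-2}|\hat\pi_n(m,p+\bar\ell_nm)|^2$. Then $B_n\leq2$ and
\begin{equation}\label{BBound}
\int_{-1}^1B_n(p)^2\,dp\leq C\min(1,D_n).
\end{equation}
Formula \eqref{Fourier} with $m'=0$ gives $\hat\pi_{n+1}(0,p)$ up to $O(\varrho|p|)$. Its term $m=0$ is $\mu(p)\hat\pi_n(0,p)$. Since $|c_p(m)|\leq C|p|m^{-2}$ for $m\neq0$, the sum of the other terms is at most $C|p|B_n(p)$ and has conditional mean $O(\varrho|p|)$. Up to $O(L\varrho|p|)$, then, $\Delta_n(p)$ is a sum over $t<n$ of martingale differences with predictable bounds $C|p||\mu(p)|^{n-1-t}B_t(p)$.

For a real martingale $S$ starting at zero with predictable bounds $b_t$ on its increments, the Azuma--Hoeffding inequality reads $\Pr[S\geq x,\ \sum b_t^2\leq v]\leq e^{-x^2/2v}$. Applying it for dyadic $v$ between $p^2L^{-2}$ and $Cp^2L$ gives, with overwhelming probability,
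$$|\Delta_n(p)|^2\leq Cj^2p^2\Big(L^{-2}+\sum_{t<n}|\mu(p)|^{2(n-1-t)}B_t(p)^2\Big)\quad\text{for all }n\leq L.$$
By Fubini's theorem, with overwhelming probability this holds outside a set of $p$ of measure $1/N$. On that set use $|\Delta_n(p)|\leq CL|p|$. The claim follows from \eqref{BBound}, Lemma~\ref{Short} and $p^2\sum_n|\mu(p)|^{2n}\leq C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Block}]\text{ }\\
Part (1): When both the $\zeta$'s and the $\eta$'s are random, the increments of $y$ are bounded and have conditional mean $O(\varrho)$. By the Azuma--Hoeffding inequality, a displacement of $\lambda$ at any time up to $L$ has negligible probability. Now apply Markov's inequality to its conditional probability given the $\zeta$'s.

\medskip\noindent Part (2): By Plancherel's theorem, $\int e^2dy$ equals, up to a negligible error,
$$\int_\R|\hat\pi_L(0,p)-\mu(p)^L|^2\,\frac{dp}{4\pi^2p^2}.$$
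The range $|p|\geq1$ contributes a constant. For the rest, use Lemma~\ref{Long} and $|\hat\pi_0(0,p)-1|\leq|p|$.

\medskip\noindent Part (3): Define $\pi_n'$ from $z'$, keeping the same $I_*$. The preceding estimates apply to it as well. Let $g_n=\pi_n-\pi_n'$ and $\epsilon=j^{-10}L^{-1/2}$. For $n\geq L/2$,
$$\int_{-1}^1|\mu(p)|^{2n}|\hat g_0(0,p)|^2\,dp\leq Cw^2L^{-3/2}=C\epsilon.$$
By the two lemmas, $\|g_n\|_{-s}^2\leq C\epsilon$ for all but $Cj^6/\epsilon=Cj^{66}$ of the times in $[L/2,L-2]$. This bound thus holds on some run of $n_0j^3+1$ consecutive times.

To improve the norm, choose a smooth compactly supported probability density $\Theta$ with $0\leq\hat\Theta\leq1$. Take it so concentrated that $(1-\hat\Theta)^2Mu\leq\gamma u$ everywhere, which is possible by \eqref{Drift}. For each possible starting time $n$ of the run, define
$$h_0=g_n,\qquad h_{t+1}=\mathcal P_{n+tn_0}(h_t-\Theta*h_t).$$
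By \eqref{OneBlock}, $\E\|h_t\|_{-s}^2\leq(\frac{1+\gamma}2)^t2^{Cj^2}$. With overwhelming probability, therefore, $\|h_{j^3}\|_{-s}\leq2^{-cj^3}$ for all these $n$. The remainder $r_t=g_{n+tn_0}-h_t$ satisfies
$$r_{t+1}=\mathcal P_{n+tn_0}\big(\Theta*g_{n+tn_0}+r_t-\Theta*r_t\big),$$
so that $\|r_{t+1}\|_2\leq\|r_t\|_2+C\|g_{n+tn_0}\|_{-s}$. At the last time $n'$ of the run we obtain
$$g_{n'}=h+r,\qquad\|h\|_{-s}\leq2^{-cj^3},\qquad\|r\|_2\leq Cj^3\sqrt\epsilon.$$

Let $|\varphi|\leq1$ be supported in $|y|\leq2\lambda$. Applying the next two transition kernels to $\varphi$ gives a function of $L^2$ norm at most $2\sqrt\lambda$. By Lemma~\ref{Smooth}, its $H^s$ norm is at most $2^{Cj^2}$. Hence
$$\Big|\int g_{n'+2}\,\varphi\Big|\leq2^{Cj^2-cj^3}+Cj^3\sqrt{\epsilon\lambda}\leq Cj^{-3/2}.$$
The mass outside $|y|\leq2\lambda$ is negligible by the proof of Part (1). Since total variation cannot increase, $\|g_L\|_1\leq Cj^{-3/2}$.
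\end{proof}

We call $\theta$ \emph{regular} if, for every kernel $Q_{\theta+n\alpha}$ with $0\leq n\leq3N$, the points and pairs of points violating the conclusions of Proposition~\ref{Block} have measure at most $e^{-c_1j^2}$. For small enough $c_1$, Fubini's theorem shows that each $\theta$ is regular with overwhelming probability. Regularity does not depend on the level averaged by $\E_j$.

\section{Spreading and the momentum drift}\label{SecDrift}

In this section $\theta$ is regular and $Q=Q_{\theta+n\alpha}$ for some $n\leq3N$. Let $0\leq\rho\leq N^2$ be supported in $|I|\leq N^2/2$, and let $\rho^+$ be its image under the block. Since area is preserved, the dissipation can be written as
\begin{equation}\label{Diss}
\cD:=\|\rho\|_2^2-\|\rho^+\|_2^2=\int\cD(z)\,dz,\qquad\cD(z)=\int Q(z,dz')\,|\rho(z)-\rho^+(z')|^2.
\end{equation}
A \emph{band} of width $S$ is a set $J=\{y<I<y+S\}$, and $(\rho)_J$ is the mean of $\rho$ over it.

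\begin{lemma}\label{Poincare}
If $J\subset\{\kappa\leq|I|\leq N^2\}$ is a band of width $S\geq w$, then, up to a negligible error,
$$\int_J|\rho-(\rho)_J|^2\,dz\leq C(S/w)^2\int_J\cD(z)\,dz.$$
\end{lemma}

\begin{proof}
For a pair satisfying Proposition~\ref{Block}(3), the two laws have a common part of mass at least $\frac12$. Integrating against it gives $|\rho(z)-\rho(z')|^2\leq4\cD(z)+4\cD(z')$. Cut $J$ into equal bands of width between $w/4$ and $w/2$. This inequality controls the variance within each of them and the differences between neighboring means. The discrete Poincar\'e inequality on an interval finishes the proof. Exceptional pairs contribute negligibly because $\rho\leq N^2$.
\end{proof}

\begin{lemma}\label{Spread}
Fix $b>0$. Start the chain, at a time at most $N$, from a probability density bounded by $N^2$ and supported in $N^b\leq|I|\leq N$. One can remove mass at the ends of blocks, at most $Cj^{-3}$ in total, so that the remaining density after $n$ steps is at most $Cj^{10}n^{-1/2}$ for all $N^{b/2}\leq n\leq N$.
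\end{lemma}

\begin{proof}
Consider the times $n=2^qL\leq N$, with $q$ an integer, beginning with the last one not exceeding $N^{b/2}$. At each of them we cut the density down to $j^{10}n^{-1/2}$. Between them its supremum cannot increase, so we need only estimate the mass removed.

During the stretch leading up to such an $n$, the integral of $\rho^2$ over $|I|\leq\kappa$ is at most $n^{-1/2}$. In the first stretch it vanishes because the steps are bounded. In later ones it is at most $4\kappa j^{20}/n$ by the previous cut. Divide the high energy region into bands of width $S=j^{-6}\sqrt n$. The means over these bands contribute at most $1/S$ to $\|\rho\|_2^2$. Lemma~\ref{Poincare} thus gives, for each block,
$$\|\rho\|_2^2\leq\frac2S+C\frac{S^2}{w^2}\,\cD=\frac2S+\frac{Cn}{j^2L}\,\cD.$$
The stretch has at least $n/2L$ blocks, so the excess of $\|\rho\|_2^2$ over $2/S$ shrinks by a factor $e^{-cj^2}$. At its end, $\|\rho\|_2^2\leq3/S$. The cut removes at most $\|\rho\|_2^2/(j^{10}n^{-1/2})\leq3j^{-4}$, and there are at most $j$ cuts.
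\end{proof}

The next lemma is where zero flux cancels the drift. We identify a function $\psi$ on $\R$ with $\psi\circ I$.

\begin{lemma}\label{DriftLemma}
Suppose that $|\psi'|\leq AN^{-1/2}$ and that $\psi'$ is supported in $2\kappa\leq|y|\leq A\sqrt N$. Then, up to a negligible error,
$$\Big|\int\rho\,(Q\psi-G\psi)\,dz\Big|\leq C_A\,j^{10}(L/N)^{1/4}\sqrt\cD.$$
\end{lemma}

\begin{proof}
We have $(Q\psi-G\psi)(z)=\int e(z,y)\psi'(y)\,dy$. Both kernels have zero flux, so $\int e(z,y)\,dz=0$ on the support of $\psi'$. With $J_y=\{|I-y|<\lambda\}$, the integral in question is therefore
$$\int dy\,\psi'(y)\int dz\,\big(\rho(z)-(\rho)_{J_y}\big)\,e(z,y).$$
By Proposition~\ref{Block}(1) and Hoeffding's inequality for $G$, we may restrict to $z\in J_y$. On this domain, Lemma~\ref{Poincare} and Proposition~\ref{Block}(2) give, up to negligible errors,
$$\iint|\rho-(\rho)_{J_y}|^2\leq C\lambda(\lambda/w)^2\cD=Cj^{13}\sqrt L\,\cD,\qquad\iint\psi'(y)^2e(z,y)^2\leq C_Aj^7N^{-1/2}.$$
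Conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{The modulus of the momentum}\label{SecAbs}

A \emph{launch} consists of a choice of the fixed levels, a regular $\theta$, a starting time at most $N$, and a starting probability density bounded by $N^2$ and supported in $N^{2/5}\leq|I|\leq2N^{2/5}$. Counting steps from the launch, put
$$Y_s=N^{-1/2}I\big(z_{L\lfloor sN/L\rfloor}\big),\qquad0\leq s\leq1.$$
Let $\B^0$ be Brownian motion with variance $\sigma_0s$.

\begin{theorem}\label{Abs}
Along every sequence of launches with $j\to\infty$, $|Y|$ converges in distribution to $|\B^0|$.
\end{theorem}

\begin{proof}
Let $R=N^{1/5}$. Choose a smooth even $\chi$ which vanishes on $[-1,1]$ and equals one outside $[-2,2]$. For $\varphi\in C_c^\infty(\R)$ put
$$\psi(y)=\varphi(0)+\frac1{\sqrt N}\int_0^y\varphi'(v/\sqrt N)\,\chi(v/R)\,dv,\qquad\Xi(y)=R^{-1}\chi'(y/R).$$
Then $\psi(y)=\varphi(y/\sqrt N)+o(1)$ uniformly, and Taylor's formula gives
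\begin{equation}\label{Taylor}
G\psi-\psi=\frac{\sigma_0L}{2N}\varphi''\Big(\frac y{\sqrt N}\Big)+\frac{\sigma_0L}{2\sqrt N}\varphi'(0)\,\Xi+O\big(L^3N^{-3/2}+L^3N^{-9/10}1_{|y|\leq3R}\big).
\end{equation}

Let $\tau_1\leq\tau_2\leq N$ be stopping times with values in $L\Z$, put $s_i=\tau_i/N$, and let $0\leq\Psi\leq1$ be determined at time $\tau_1$. Remove mass as in Lemma~\ref{Spread}. For $n\geq N^{1/5}$, let $\rho_n$ be the density of $z_n$, weighted by $\Psi$, on the surviving paths with $\tau_1\leq n<\tau_2$. We claim that, uniformly in these choices,
\begin{equation}\label{Mart}
\E_j\Big[\Psi\Big(\varphi(Y_{s_2})-\varphi(Y_{s_1})-\frac{\sigma_0}2\int_{s_1}^{s_2}\varphi''(Y_s)\,ds\Big)\Big]=\frac{\sigma_0L}{2\sqrt N}\,\varphi'(0)\sum_{n\in L\Z}\int\rho_n\Xi\,dz+o(1).
\end{equation}
The removed paths and the first $N^{1/5}$ steps contribute $o(1)$ to the left side. The rest of the increment of $\psi$ has weighted mean $\sum_n\int\rho_n(Q\psi-\psi)$.

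We first replace $Q$ by $G$. On a time interval $[m,2m]$ we have $\rho_n\leq h:=Cj^{10}m^{-1/2}$. Moreover, $\rho_{n+L}$ is the sum of a part of $\rho_n^+$ and of a source $f_n$ coming from the paths with $\tau_1=n+L$. Hence
$$\|\rho_{n+L}\|_2^2\leq\|\rho_n^+\|_2^2+2h\|f_n\|_1.$$
The sources have total mass at most one, so the dissipations of the blocks in this interval add up to at most $3h$. By Lemma~\ref{DriftLemma} and the Cauchy--Schwarz inequality, the replacement costs at most
$$Cj^{10}(L/N)^{1/4}(hm/L)^{1/2}\leq Cj^{-10}(m/N)^{1/4}.$$
The sum over dyadic $m$ tends to zero. The error in \eqref{Taylor} also sums to $o(1)$, since $\sum_n\int_{|I|\leq3R}\rho_n\leq Cj^{10}N^{7/10}$. This proves \eqref{Mart}.

For even $\varphi$, the right side of \eqref{Mart} is $o(1)$. Taking a bump of width $A$ and stopping at the first exit from $(-A,A)$ shows that $\sup|Y|\geq A$ has probability at most $CA^{-2}+o(1)$. For even $\varphi$ with values in $[0,1]$, apply \eqref{Mart} to $\varphi^2$ with weight one and to $\varphi$ with weight $\varphi(Y_{s_1})$. This gives
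$$\E_j|\varphi(Y_{s_2})-\varphi(Y_{s_1})|^2\leq C\,\E_j(s_2-s_1)+o(1).$$
By Aldous' criterion \cite{Aldous}, $|Y|$ is tight. Its limit points are continuous because the jumps are $O(L/\sqrt N)$. They start at zero and solve the martingale problem for $\frac{\sigma_0}2\partial^2$ with even test functions. The heat semigroup preserves evenness, so this problem has the unique solution $|\B^0|$.
\end{proof}

\section{Crossing the low energy region}\label{SecSign}

Return for a moment to the deterministic system. Let $\Gamma(r)$ be the volume of the set of points $(\theta,z)$ with $|I(z)|\geq r$ whose next visit to $\{|I|\geq r\}$ occurs with the opposite sign of $I$. Conservation of volume has two consequences.
\begin{enumerate}[(F1)]
\item The points which visit both $\{I\geq r\}$ and $\{I\leq-r\}$ within $n$ steps have volume at most $n\Gamma(r)$.
\item Crossings lasting more than $n$ steps contribute at most $2r/n$ to $\Gamma(r)$.
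\end{enumerate}
For (F2), note that the first $n$ images of their starting set are disjoint subsets of $\{|I|<r\}$.

Put $\bar r=2^{j^{1/3}}$, and let $\cO_j$ be the event that $\Gamma(r)\geq r^{-5}$ for some integer $r\in[2\kappa,\bar r]$. This says that crossings occur for some $\theta$. We need them to be well distributed in time.

Let $C_2$ bound the change of $I$ in one step. For integers $r\in[2\kappa,\bar r]$ and $n\leq\bar r^7$, let $A_{r,n}(\theta)$ be the area of the set of $z_0$ such that $I(z_0)$ and $I(z_n)$ have opposite signs and moduli in $[r,r+C_2]$. Set $n_1=\lfloor N^{1/20}\rfloor$. We call $\theta$ \emph{open} if
$$\E_jA_{r,n}(\theta+t\alpha)\geq\bar r^{-13}\quad\text{for some such $r,n$ and some }0\leq t<n_1.$$
We call $\theta$ \emph{transparent} if $\theta+m\alpha$ is open for all but $N/\bar r$ of the integers $0\leq m\leq2N$.

\begin{lemma}\label{Open}
If $\|(\ell^0)'\|_\infty\leq2^{\sqrt j}$, then for every $\theta$,
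$$\Pr[\cO_j\text{ occurs and $\theta$ is not transparent}]\leq\bar r^{-50}.$$
\end{lemma}

\begin{proof}
Let $i=\lceil(7\nu+100)j^{1/3}\rceil$. Fix $A=A_{r,n}$, and let $\bar A$ be its average over all levels $i,i+1,\dots$. Given the lower levels, $A-\bar A$ and $\E_jA-\bar A$ are bounded and centered. Their values at $\theta,\theta'$ are independent unless $\theta-\theta'$ lies within $2^{1-i}$ of some $m\alpha$ with $|m|\leq\bar r^7$.

The function $\bar A$ has Lipschitz constant at most $C\bar r^72^{\sqrt j}/a_i\leq2^{Cj^{2/3}}$. To see this, let $|\theta-\theta'|\leq2^{-i-2}$. Each of the $n$ flight times contains its own coefficient of level $i$, which enters no other flight time and has weight exactly $a_i$ at both $\theta$ and $\theta'$. Given all remaining coefficients, the two vectors of flight times have product laws. These are translates of each other by at most $C2^{\sqrt j}|\theta-\theta'|$ in each coordinate, which gives the bound.

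By Assumption III, the points $t\alpha$ with $t<n_1$ have discrepancy $O(n_1^{-c})$, see \cite[Ch.~2]{KN}. This controls both the fraction of dependent pairs along the rotation and the time average of $\bar A$. Comparing with $\bar A$ on both sides, we get
$$\E\Big|\frac1{n_1}\sum_{t<n_1}\E_jA(\theta+t\alpha)-\int_0^1A(\theta')\,d\theta'\Big|^2\leq C\bar r^{-93}.$$
On $\cO_j$, (F2) provides $r$ and $n\leq Cr^6$ with $\int A_{r,n}\geq cr^{-11}\geq\bar r^{-12}$. Chebyshev's inequality and a sum over $r,n$ show that $\cO_j$ occurs with $\theta$ not open with probability at most $\bar r^{-60}$. Markov's inequality completes the proof.
\end{proof}

\begin{theorem}\label{Signed}
Along every sequence of launches with transparent $\theta$ and $j\to\infty$, $Y$ converges in distribution to $\B^0$.
\end{theorem}

\begin{proof}
The process $Y$ is tight, because $|Y|$ has a continuous limit and the jumps of $Y$ vanish. It suffices to show that the right side of \eqref{Mart} tends to zero for all $\varphi$ and deterministic $0<s_1<s_2$. We need remove no mass after time $\tau_1$. From then on the weighted density $\rho_m$ evolves freely under the chain, and we continue it beyond $\tau_2$. It is bounded by $h=Cj^{10}N^{-1/2}$. We omit negligible errors below.

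Let $J_\pm=\{\kappa<\pm I<3R\}$ and $d_m=\|\rho_m\|_2^2-\|\rho_{m+3n_1}\|_2^2$. Take $m\leq m'\leq m''\leq m+2n_1$ and $J,J'\in\{J_+,J_-\}$. Suppose the chain, started from area measure, carries a mass $v$ from $J$ at time $m'$ to $J'$ at time $m''$. Along these paths, compare
$$(\rho_{m'})_J,\qquad\rho_{m'}(z_{m'}),\qquad\rho_{m''}(z_{m''}),\qquad(\rho_{m''})_{J'}.$$
The outer differences are controlled by Lemma~\ref{Poincare}. The middle one is controlled by the identity \eqref{Diss} for the kernel from $m'$ to $m''$. We obtain
$$v\,|(\rho_{m'})_J-(\rho_{m''})_{J'}|^2\leq CR^2d_m.$$
For $J=J'$ we always have $v\geq1$, since $n_1=o(R)$. If the angle at time $m$ is open, some choice with $J\neq J'$ has $v\geq\frac12\bar r^{-13}$. The function $\Xi$ has integral $\pm1$ over $J_\pm$ and $\|\Xi\|_2\leq1$. With Lemma~\ref{Poincare} once more, this gives
$$\Big|\int\rho_m\Xi\,dz\Big|^2\leq C\bar r^{13}R^2d_m$$
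at the open times. At the other times we use $|\int\rho_m\Xi|\leq Ch$. As $\sum_md_m\leq3n_1h$,
$$\frac L{\sqrt N}\sum_{\tau_1\leq m<\tau_2}\Big|\int\rho_m\Xi\,dz\Big|\leq CL\big(\bar r^{13}R^2n_1h\big)^{1/2}+\frac{CLj^{10}}{\bar r}.$$
This tends to zero because $R^2n_1h\leq Cj^{10}N^{-1/20}$.
\end{proof}

A Brownian path crosses the origin, so this theorem reproduces its own hypothesis on larger scales.

\begin{lemma}\label{Persist}
If $j$ is large and $\|(\ell^0)'\|_\infty\leq2^{\sqrt j}$, then outside an event of probability $j^{-2}$, the event $\cO_j$ implies $\cO_{j'}$ for all $j^3\leq j'\leq j^9$.
\end{lemma}

\begin{proof}
Let $\theta$ be uniform, let $z_0$ be uniform on $N^{2/5}\leq I\leq N^{2/5}+1$, and put $r=\lceil\sqrt N\rceil$. For regular transparent $\theta$, Theorem~\ref{Signed} shows that the chain visits both $\{I\geq r\}$ and $\{I\leq-r\}$ within $N$ steps with probability at least $c$. This is uniform, since the theorem applies to all sequences of launches, even with $\ell^0$ varying between fixed bounds.

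By Lemma~\ref{Open}, outside an event of probability $C\bar r^{-50}$, the event $\cO_j$ implies that such $\theta$ have measure at least $\frac12$. By Lemma~\ref{Replica}, outside a further event of probability $CN^{-2}$, a volume at least $c/4$ of deterministic trajectories makes both visits. Then (F1) gives $\Gamma(r)\geq c/(4N)\geq r^{-5}$. This $r$ is admissible in the definition of $\cO_{j'}$ for $j^3\leq j'\leq j^9$.
\end{proof}

\section{Proof of main results}\label{SecMain}

\begin{proof}[Proof of Theorem~\ref{Main}]\text{ }\\
Part (1): For $0<b\leq\frac25$, let $T_j(b)$ be the first $n$ with $|I(z_n)|\geq N^b$, and write $T_j=T_j(\frac25)$. Let the initial point have a bounded, compactly supported density $g$. For each $\theta$, the chain has a uniformly bounded density on each event $\{T_j(b)=n\}$. Discard those $n\leq N$ for which this event has mass less than $CN^{-2}$. After normalization, the others give densities bounded by $N^2$.

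For regular $\theta$, Lemma~\ref{Spread} bounds the density $\lfloor N^{9/10}\rfloor$ steps later by $Cj^{10}N^{-9/20}$, up to a mass $Cj^{-3}$. The region $|I|<(2N)^{2/5}$ has area $O(N^{2/5})$. Under the joint law of the profile and the initial point, it follows that
\begin{equation}\label{Escape}
\Pr\big[T_j(b)\leq N,\ T_{j+1}>T_j(b)+N^{9/10}\big]\leq Cj^{-3}.
\end{equation}
By the Borel--Cantelli lemma and Fubini's theorem, for almost every profile and almost every initial point these events occur only finitely often, for each rational $b$.

An active point has $T_j(b)\leq N$ for some rational $b$ and infinitely many $j$. Induction then gives $T_j\leq N$ and $T_{j+1}\leq T_j+N^{9/10}$ for all large $j$, so $T_j=O(N^{9/10})$. Conversely, a point with $T_j\leq N$ infinitely often is active. Thus
\begin{equation}\label{Indicator}
1_{\{T_j\leq N^{19/20}\}}\longrightarrow1_\cA\quad\text{almost everywhere}.
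\end{equation}

Now take $g$ uniform on the shell $2^{2i/5}\leq|I|<2^{2(i+1)/5}$, where $T_i=0$. The bound \eqref{Escape} with $b=\frac25$ holds uniformly for $j\geq i$. The fraction of the shell on which $T_j\leq2^j$ fails for some $j\geq i$ therefore has mean at most $Ci^{-2}$. These means are summable, so the fractions tend to zero almost surely. This proves Part (1).

\medskip\noindent Part (2): Let $y^N$ be the polygonal path on $[0,1]$ with $y^N_{n/N}=N^{-1/2}I(z_n)$, and let $\Psi$ be a bounded Lipschitz functional on $C[0,1]$. Let $g$ again be bounded and compactly supported. Almost surely, the measure of the irregular $\theta$ tends to zero. For regular $\theta$, decomposing according to the value of $T_j$ as above produces launches. The path before $T_j$ is $o(1)$, and a delay of $N^{19/20}$ steps does not affect the limit. By Theorem~\ref{Abs}, almost surely
$$\int g\,\E_j\Big[1_{\{T_j\leq N^{19/20}\}}\big(\Psi(|y^N|)-\E\Psi(|\B^0|)\big)\Big]\,d\theta\,dz_0\longrightarrow0.$$
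Lemma~\ref{Replica} and the Borel--Cantelli lemma allow us to remove $\E_j$. By \eqref{Indicator} we may replace the indicator by $1_\cA$.

Use a countable convergence-determining family of $\Psi$ and a countable $L^1$-dense family of densities $g$. For almost every profile we conclude that $|y^N|$ converges to $|\B^0|$ along $N=2^j$, under every absolutely continuous law on $\cA$.

A general time horizon is comparable to a power of two, so Brownian scaling extends the convergence to all horizons. The number of kicks before time $st$ is $st/\int\ell+o(t)$, uniformly in $\theta$ and bounded $s$. Between kicks $K-I$ is bounded. This proves Part (2), with the constant \eqref{Sigma}.

\medskip\noindent Part (3): By Lemma~\ref{Persist} and the Borel--Cantelli lemma, almost surely $\cO_j$ either holds for all large $j$ or fails for all large $j$.

In the first case, Lemma~\ref{Open} shows that the measure of the non-transparent $\theta$ tends to zero almost surely. Repeating Part (2) with Theorem~\ref{Signed} shows that $t^{-1/2}K_{st}$ converges to $\B_s$.

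In the second case, $\Gamma(r)<r^{-5}$ for all large integers $r$. By (F1), the points which visit both $\{I\geq N^{1/4}\}$ and $\{I\leq-N^{1/4}\}$ within $N$ steps have volume $O(N^{-1/4})$, which is summable in $j$. For almost every active point, the sign of $I(z_{T_j})$ is therefore eventually a constant $\pm$, and $\pm I(z_n)\geq-N^{1/4}$ for all $n\leq N$ and all large $j$. Thus $\cA$ splits into the invariant sets
$$\cA_\pm=\Big\{\limsup_{t\to\infty}\frac{\log\max(1,\pm K_t)}{\log t}\geq\frac25\Big\}.$$
Both have infinite volume, because most points of the shells in Part (1) keep their initial sign at all the times $T_j$. On $\cA_\pm$, Part (2) gives the limit $\pm|\B_s|$.

In both cases the statement about the position follows from
$$t^{-3/2}X_{st}=t^{-3/2}X_0+\int_0^st^{-1/2}K_{rt}\,dr.$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Example}]
Take $j$ large, $r=\lfloor\bar r\rfloor$, and $i$ as in Lemma~\ref{Open}. With new independent coefficients $\xi_m^0$, $m\in\Z/2^i\Z$, put
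$$\ell^0(\theta)=3+\sum_m\xi_m^0\,\beta(2^i\theta-m).$$
Then $1\leq\ell^0\leq5$ and $\|(\ell^0)'\|_\infty\leq2^{\sqrt j}$. Fix the coefficients in \eqref{Profile}. Let $P$ be the Markov kernel on $\T\times\T\times\R$ obtained by resampling the $\xi_m^0$ at every step. For $r^3$ steps it gives the law of the true trajectory averaged over $\ell^0$.

Let $f(\theta,x,k)$ be the probability under $P$ of reaching $\{k\geq r\}$ before $\{k\leq-r\}$. Conservation of volume and zero flux give $\int(Pf-f)=\int(Pf^2-f^2)=0$. Since $Pf=f$ on $|k|<r$, the upward crossing flux is
$$\int_{k\leq-r}Pf=\int f(f-Pf)=\tfrac12\mathcal E,\qquad\mathcal E:=\int\E\,|f(\theta+\alpha,z_1)-f(\theta,z_0)|^2\,d\theta\,dz_0.$$

The flight time has a uniformly bounded density. For $|k|\geq\delta$ and $m\neq0$, the mean of $e^{2\pi\mathrm imk\ell(\theta)}$ therefore has modulus at most $1-c_\delta$. Let $\bar f$ be the average of $f$ over $x$. Expanding in Fourier series in $x$, we find that on $|k|\geq\delta$ both $f$ and $f(\theta+\alpha,\cK\,\cdot)$ are within $C_\delta\sqrt{\mathcal E}$ of $\bar f$ in $L^2$. Consequently
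$$\bar f(\theta+\alpha,k+F(x))-\bar f(\theta,k)$$
has $L^2$ norm at most $C_\delta\sqrt{\mathcal E}$ on the set where $|k|\geq\delta$ and $|k+F(x)|\geq\delta$. This difference is bounded by one and vanishes for $|k|>r+C$. Its integral over all $\theta$ and $k$ equals $F(x)$. Hence
$$\int(|F(x)|-4\delta)_+^2\,dx\leq C_\delta\,r\,\mathcal E,$$
and a small fixed $\delta$ gives $\mathcal E\geq c/r$.

Property (F2) holds for $P$ as well. The contribution to $\Gamma(r)$ of crossings lasting at most $r^3$ steps thus has mean at least $c/r$. As in Lemma~\ref{Open}, its variance is at most $C\bar r^{-93}$. So $\cO_j$ has probability tending to one. By Fubini's theorem, for large $j$ some fixed $\ell^0$ has $\Pr[\cO_j]\geq1-\epsilon/2$. By Lemma~\ref{Persist}, $\cO_{j'}$ then holds for all large $j'$ with probability at least $1-\epsilon/2-\sum_{j'\geq j}(j')^{-2}\geq1-\epsilon$.
\end{proof}

\appendix

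\section{A Lyapunov function for the wave vectors}

\begin{lemma}\label{Lyap}
There is an $n_0\geq2$ such that, for every sufficiently small $s>0$, \eqref{Drift} holds with suitable constants for all products $M$ of $n_0$ kernels \eqref{Kernel} with parameters in $[\ell_-,\ell_+]$.
\end{lemma}

\begin{proof}
We begin with the independent random matrices of determinant one
$$A_n(m,p)=(m-F'(\vartheta_n)p',\,p'),\qquad p'=p-\ell_nm,$$
where the $\vartheta_n$ are uniform and the $\ell_n\in[\ell_-,\ell_+]$ are arbitrary. We use Furstenberg's entropy argument \cite{Fur}; see \cite{GK} for the general nonstationary theory.

For a bounded probability density $f$ on the projective line with normalized measure, put $\operatorname{Ent}f=\int f\log f\geq0$. Let $B$ be the product of two consecutive matrices and $\bar f=\E B_*f$. The projective Jacobian of $B$ at a unit vector $v$ is $|Bv|^{-2}$, whence
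\begin{equation}\label{Entropy}
2\,\E\int f(v)\log|Bv|\,dv=\operatorname{Ent}\bar f-\operatorname{Ent}f+\E\operatorname{KL}(B_*f\,|\,\bar f),
\end{equation}
with $\operatorname{KL}$ the relative entropy. The last term is lower semicontinuous on the compact space of probability measures and parameters. It cannot vanish. If it did, $B_*f$ would not depend on the two angles. The measures entering the two shears would each be invariant under a nontrivial shear, and hence concentrated on the line $p=0$. But the flight between the shears moves that line. The last term is thus at least some $h>0$.

Now start from any unit vector $v$. At the first step, or else at the second, $|p'|$ is bounded below. The shear subtracts $F'(\vartheta_n)$ from the bounded slope $m/p'$, and $F'(\vartheta_n)$ has an absolutely continuous law by Assumption II. Apart from a mass $\epsilon$, the direction after two steps therefore has density at most $C_\epsilon$. Summing \eqref{Entropy},
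$$\E\log|A_n\cdots A_1v|\geq(1-\epsilon)\,nh/4-C\epsilon n-C_\epsilon.$$
Choose $\epsilon$ and then $n=n_0\geq2$ so that the right side is at least one. The matrices and their inverses are bounded, so for small $s$,
\begin{equation}\label{Moment}
\E|A_{n_0}\cdots A_1v|^{-2s}\leq1-s
\end{equation}
uniformly in $v$ and the parameters.

Let $q_0,q_1,\dots$ evolve with the kernels \eqref{Kernel}. Integration by parts gives $|c_p(r)|\leq C|r|^{-3}$ for $|r|>2\|F'\|_\infty|p|$. Hence the ratio $(1+|q_n|)/(1+|q_{n+1}|)$ has a uniformly bounded conditional second moment. This proves $Mu\leq Cu$, and also that $u(q_{n_0})/u(q_0)$ is uniformly integrable.

As $|p|\to\infty$,
$$\sum_r|c_p(r)|^2e^{2\pi\mathrm itr/p}=\int_0^1e^{-2\pi\mathrm ip(F(\vartheta+t/p)-F(\vartheta))}\,d\vartheta\longrightarrow\int_0^1e^{-2\pi\mathrm itF'(\vartheta)}\,d\vartheta.$$
Thus, if $|q_0|\to\infty$, $q_0/|q_0|\to v$ and the parameters converge, then $q_{n_0}/|q_0|$ converges in law to $A_{n_0}\cdots A_1v$. By \eqref{Moment} and compactness, $Mu\leq(1-s/2)u$ outside some ball of radius $\Lambda$.

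For $|q|\geq\Lambda$ we have $MU\leq Mu\leq\gamma U$. For $|q|\leq\Lambda$ the function $U$ is maximal, so $MU\leq U$. The inequality is strict if $q\neq0$. Indeed, $p'\neq0$ at one of the first two steps, and $e^{-2\pi\mathrm ip'F}$ is not a trigonometric polynomial, since a unimodular trigonometric polynomial is a monomial. The law after that step therefore has unbounded support. By the moment bound above, so does the law of $q_{n_0}$. Finally, $MU$ is continuous in $q$ and in the parameters, and compactness of $\{1\leq|q|\leq\Lambda\}$ gives the last inequality in \eqref{Drift}.
\end{proof}

\section{Smoothing by two flights}

\begin{lemma}\label{Smooth}
There is a $c_0>0$ such that the kernel $P_2$ of any two consecutive steps of the chain satisfies
$$\|P_2(z,\cdot)-P_2(z',\cdot)\|_1\leq2^{Cj^2}|z-z'|^{c_0}$$
for $z,z'$ in the region $\kappa/2\leq|I|\leq2N^2$.
\end{lemma}

\begin{proof}
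The two flight times $t=(t_1,t_2)$ are independent, with densities satisfying $\|f\|_\infty+\|f'\|_1\leq2^{Cj^2}$. We may omit the last kick and consider $Z(z,t)=\Phi^{t_2}\cK\Phi^{t_1}z$. Its first two derivatives are at most $N^C$. Comparing the Hamiltonian vector fields before and after the kick gives
$$|\det\partial_tZ|=|\mathcal J(\Phi^{t_1}z)|,\qquad\mathcal J(x,k)=k\,(k+F(x))\,F'(x)-V'(x)F(x).$$

On an energy curve parametrized by $x$, we have $\mathcal J/k^2=F'+O(1/|k|)$ with any fixed number of derivatives. The zeros of $F'$ are finite in number and of finite order. Recall that if $|g^{(d)}|\geq1$ on an interval, then $\{|g|\leq\delta\}$ has measure at most $C_d\delta^{1/d}$ there \cite{CCW}. It follows that $|\mathcal J(\Phi^{t_1}z)|\leq2\delta$ has probability at most $2^{Cj^2}\delta^{1/d}$, for some fixed $d$ and all $0<\delta\leq1$.

Let $\varphi$ be smooth with $|\varphi|\leq1$. In the mean of $\varphi(Z(z,t))$, insert a smooth function of $\mathcal J(\Phi^{t_1}z)/\delta$ which vanishes for $|\mathcal J|\leq\delta$ and equals one for $|\mathcal J|\geq2\delta$. On its support,
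$$\partial_z(\varphi\circ Z)=\partial_t(\varphi\circ Z)\,(\partial_tZ)^{-1}\partial_zZ.$$
Integration by parts in $t$ bounds the $z$-gradient of the truncated mean by $2^{Cj^2}\delta^{-2}$. For small $|z-z'|$, the distance in question is therefore at most $2^{Cj^2}(\delta^{1/d}+\delta^{-2}|z-z'|)$. Take $\delta=|z-z'|^{1/3}$.
\end{proof}

\end{document}
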